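\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sx}{\mathsf x}
\newcommand{\sa}{\mathsf a}
\newcommand{\eu}{\mathsf{eu}}
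\newcommand{\sign}{\mathrm{sign}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\conv}{conv}

\title{Diagonal alternants and minimal models of $(\ft\oplus\ft^*)/W$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every Weyl group $W$, we show that the normalized blow-up of the reduced singular locus of $(\ft\oplus\ft^*)/W$ is crepant and terminal. In simply laced types it is a $\Q$-factorial terminalization. We also extend Haiman's theorem on diagonal alternants beyond type $A$. The symbolic powers of the ideal of the reflection arrangement in $\ft\oplus\ft^*$ are the integral closures of the powers of the ideal generated by alternants if and only if $W$ has no factor $E_7$ or $E_8$. One alternant for each special representation suffices, and the obstruction comes from the exceptional characters of degrees $512$ and $4096$. The two ideals themselves are equal exactly in types $A_n$, $B_2$, $G_2$ and $D_4$. This settles the comparison between the two known blow-up presentations of the universal centralizer of a simply connected group.
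\end{abstract}
\maketitle

\section{Main results}

\subsection{}
Let $W$ be the Weyl group of a root system in $\ft^*$, where $\ft$ is a complex vector space of dimension $r$. We identify $\ft$ with $\ft^*$ by an invariant Euclidean form, write points of $V:=\ft\oplus\ft^*$ as pairs $(x,y)$, and put $A:=\cO(V)$. For $d\ge0$ let
\[
I^{(d)}:=\bigcap_{\alpha>0}\big(\alpha(x),\alpha(y)\big)^d,\qquad I:=I^{(1)},\qquad
Y:=\Proj\bigoplus_{d\geq0} I^{(d)},\qquad X:=Y/W.
\]
For $S_n$ acting on $\C^n$, the scheme $X$ is the Hilbert scheme of $n$ points in the plane \cite{Ha}. In general it is Kivinen's Lie-theoretic Hilbert scheme \cite{K2}. Its definition involves all symbolic powers of $I$ at once. Our first theorem constructs it from the single ideal $I^W\subset A^W$, which is the ideal of the reduced singular locus of $V/W$. A bar over an ideal denotes integral closure.

\begin{Theorem}\label{thm:model}
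For every Weyl group $W$ and every $d\ge1$, we have $I^{(2d)}=\overline{(I^W)^dA}$. The normalized blow-up of $V/W$ along its reduced singular locus is isomorphic to $X$. It is crepant over $V/W$ and has terminal singularities. If $W$ is simply laced, it is a $\Q$-factorial terminalization of $V/W$.
\end{Theorem}

\begin{Remark}
The existence of $\Q$-factorial terminalizations follows from the minimal model program \cite{BCHM}, which gives no explicit ideal to blow up. Such models of $V/W$ are studied in \cite{BL}, and Kivinen identifies them with $X$ in simply laced types \cite[Theorem 6.2]{K2}. For dihedral groups, the blow-up of the singular locus is analyzed in \cite{BBFJLS}.
\end{Remark}

\subsection{Alternants}
We call the elements of $A^{\sign}$ \emph{alternants}, and let $I_{\sign}\subseteq I$ be the ideal they generate. In type $A$, Haiman proved that $I^{(d)}=I_{\sign}^d$ for all $d$ \cite[Corollary 3.8.3]{Ha}. In type $B_3$, Kivinen found that $I\ne I_{\sign}$ \cite{K2}.

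For $\tau\in\Irr W$, put $\tau^\dagger:=\tau\otimes\sign$, and let $b_\tau$ be the lowest degree in which $\tau$ occurs in $\cO(\ft)$. A special representation $E$, in the sense of Lusztig, occurs exactly once in degree $b_E$. We call a special representation $E$ \emph{exceptional} if $E^\dagger$ is not special. For irreducible $W$ there are three of these, one of degree $512$ in type $E_7$ and two of degree $4096$ in type $E_8$ \cite[Chapter 4]{Lu}.

\begin{Definition}
For a special representation $E$, let $S_E$ be the space of alternants $\sum_i g_i(x)g_i'(y)$ in which the $g_i$ are $E$-isotypic of degree $b_E$ and the $g'_i$ have degree $b_{E^\dagger}$. If $E$ is not exceptional, then $S_E$ is a line, and we let $\Delta_E$ be a generator.
\end{Definition}

For the symmetric group, the $\Delta_E$ are the Garsia--Haiman determinants. Similar polynomials were attached to principal nilpotent pairs in \cite{Gi}.

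Let $X_{\sign}:=\Proj\big(A^W\oplus\bigoplus_{d\ge1}(A^{\sign})^d\big)$ be the blow-up of $V/W$ along the alternants. We let $\C^*$ act on $X_{\sign}$ through $(x,y)\mapsto(t^{-1}x,ty)$.

\begin{Theorem}\label{thm:alt}
Let $W$ act irreducibly on $\ft$. The following are equivalent.
\begin{enumerate}
\item[(a)] $W$ is not of type $E_7$ or $E_8$.
\item[(b)] $I^{(d)}=\overline{I_{\sign}^d}$ for all $d\geq1$.
\item[(c)] $I^{(2)}=\overline{I^2}$.
\item[(d)] The number of $\C^*$-fixed points of $X_{\sign}$ equals the number of two-sided cells of $W$.
\end{enumerate}
If these conditions hold, then $X$ is the normalization of $X_{\sign}$, and \textup{(b)} remains true with $I_{\sign}$ replaced by the ideal generated by the polynomials $\Delta_E$.
\end{Theorem}

For example, seventeen explicit polynomials determine all the ideals $I^{(d)}$ in type $E_6$. Statement (d) is \cite[Conjecture 3.3]{K2}, where it is attributed to Bonnaf\'e. That conjecture is therefore false in types $E_7$ and $E_8$ and true in all other types.

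Without integral closure, the answer is different.

\begin{Theorem}\label{thm:equal}
Let $W$ be irreducible. Then $I=I_{\sign}$ if and only if $W$ has type $A_n$, $B_2$, $G_2$ or $D_4$.
\end{Theorem}

\begin{Remark}\label{rem:prod}
For a product of Weyl groups, each of $I^{(d)}$, $I_{\sign}$, $I^W$ is the tensor product of the corresponding ideals, and $X$ is the product of the corresponding varieties. So the statements about these objects can be checked one factor at a time. We do not decide whether the normalizations above are needed, nor whether $I^d=I^{(d)}$ outside types $E_7$ and $E_8$.
\end{Remark}

\subsection{The universal centralizer}
Let $G$ be a reductive group with simply connected derived subgroup and maximal torus $T$. Its universal centralizer has two presentations by affine blow-ups. That of Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM} uses the ideal $I_\cap(G):=\bigcap_\alpha(\alpha-1,\alpha^\vee)$ of $\cO(T^*T)$. That of Gannon and Ginzburg \cite{GG}, obtained with Demazure operators, uses the ideal $I_{\sign}(G)$ generated by $\cO(T^*T)^{\sign}$. So the blow-ups of these two ideals have one affine chart in common. In \cite[\S1.2]{GG}, the ideals are expected to differ in general. The next result compares both the ideals and their full blow-ups.

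\begin{Corollary}\label{cor:group}
\begin{enumerate}
\item[(i)] We have $I_{\sign}(G)=I_\cap(G)$ if and only if every simple factor of $G$ has type $A_n$, $B_2$, $G_2$ or $D_4$.
\item[(ii)] We have $\overline{I_{\sign}(G)^d}=\bigcap_\alpha(\alpha-1,\alpha^\vee)^d$ for all $d$ if and only if $G$ has no factor $E_7$ or $E_8$. In that case the two ideals have the same normalized blow-up.
\item[(iii)] The normalized blow-up of the reduced singular locus of $T^*T/W$ is always crepant and terminal.
\end{enumerate}
\end{Corollary}

\subsection{Outline}
Theorems \ref{thm:model} and \ref{thm:alt} are statements about base points on $X$, and these can be tested at the fixed points of a two-dimensional torus. In Section \ref{sec:CM} we deform $X$ to the Calogero--Moser space. This is an instance of the twistor deformations of Kaledin and Namikawa \cite{Ka,Na}; compare \cite{BL}. In Section \ref{sec:fixed} we compute the weights at the fixed points. In Section \ref{sec:base} we use Verma modules to find sections with exactly these weights. In types $E_7$ and $E_8$, the missing section is a Poisson bracket of two deformed alternants. Section \ref{sec:equal} proves Theorem \ref{thm:equal}, independently of Sections \ref{sec:CM}--\ref{sec:base}, and then Corollary \ref{cor:group}.

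\section{The Calogero--Moser family}\label{sec:CM}

\subsection{Dunkl operators}
Let $K:=\cO(\ft\times\ft_\reg)[c]$, where $y$ is the variable in $\ft_\reg$. Give $x,y,c$ the bidegrees $(1,0),(0,1),(1,1)$, and let $\TT=(\C^*)^2$ be the corresponding torus. An element of bidegree $(i,j)$ has \emph{$x$-degree} $i$ and \emph{Euler degree} $j-i$. The associated $\C^*$-actions are called \emph{$x$-scaling} and the \emph{Euler action}.

The rational Cherednik algebra at $t=0$ is the subalgebra $H\subset K\rtimes W$ generated by $\C[y,c]$, $W$, and the commuting elements
\[
\sx_\xi:=\langle x,\xi\rangle+c\sum_{\alpha>0}\frac{\alpha(\xi)}{\alpha(y)}s_\alpha,\qquad \xi\in\ft.
\]
Put $P:=H\cdot1\subset K$. This module is isomorphic to $He$, where $e$ is the symmetrizer. We use the following facts from \cite[\S\S1, 3, 4]{EG}; see also \cite{BR}.
\begin{itemize}
\item $H=\C[y,c]\otimes\C[\sx]\otimes\C W$. In particular, setting $c=0$ identifies $P/cP$ with $A$.
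\item The center of $H$ is $Z:=P^W$. It is a normal Gorenstein domain, free of finite rank over $\C[\sx]^W\otimes\C[y]^W[c]$. The $Z$-modules $H$ and $P$ are Cohen--Macaulay, and $H=\End_ZP$.
\item There is a \emph{Fourier automorphism} $\sx\mapsto y$, $y\mapsto-\sx$ of $H$, which fixes $W$ and $c$.
\end{itemize}
The function $\eu:=\langle x,y\rangle$ belongs to $Z$. Put $\cZ:=\Spec Z$. For a scheme over $\cZ$, the subscripts $0$ and $1$ denote the fibers over $c=0$ and $c=1$. We write $\{\sx=0\}$ and $\{y=0\}$ for the zero loci of $\C[\sx]^W_+$ and $\C[y]^W_+$.

The $Z$-module $\cL:=P^{\sign}$ is reflexive of rank one. Let $\cL^{[d]}\subset K$ be the reflexive hull of its $d$th power, and set
\[
\cR:=\bigoplus_{d\ge0}\cR_d\subset K[z],\qquad \cR_d:=\cL^{[d]}z^d,\qquad \cX:=\Proj\cR .
\]
Here $z$ has bidegree $(0,0)$, and we identify $\cR_1$ with $\cL$. The Fourier automorphism acts on $\cR$ and exchanges the two degrees.

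\subsection{Reduction to rank one}
The next lemma is a form of the Bezrukavnikov--Etingof isomorphism \cite{BE}.

\begin{Lemma}\label{lem:local}
Let $L\subseteq W$ be a parabolic subgroup, and let $\ft^\circ$ be the set of $y\in \ft$ whose stabilizer lies in $L$. The algebras $\cR$ for $(W,\ft)$ and for $(L,\ft)$ have the same pullback to $\ft^\circ/L$.
\end{Lemma}

\begin{proof}
Let $P_\alpha\subset K$ be the module $P$ for the group $\langle s_\alpha\rangle$, with $\beta(y)$ inverted for all positive roots $\beta\ne\alpha$. The intersection $P':=\bigcap_\alpha P_\alpha$ is $W$-stable. It is therefore stable under each $\sx_\xi$, so $P\subseteq P'$. Since $P_\alpha\cap cK=cP_\alpha$, the module $P'/cP'$ embeds in $\bigcap_\alpha P_\alpha/cP_\alpha=A$. Thus $P'=P+cP'$, and induction on the $x$-degree gives $P'=P$.

It follows that the modules $P$ for $W$ and for $L$ agree over $\ft^\circ$. The map $\ft^\circ/L\to\ft/W$ is \'etale, and $\ft\times_{\ft/W}\ft^\circ/L=W\times^L\ft^\circ$. So $Z$ and $\cL$ pull back to their analogues for $L$, and hence so do the reflexive powers of $\cL$.
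\end{proof}

For $W=\{\pm1\}$ and $\ft=\C$, consider the polynomial ring on
\begin{equation}\label{eq:rank1}
u_1=yz,\qquad u_2=(x+c/y)z,\qquad v_1=y/z,\qquad v_2=(x-c/y)/z .
\end{equation}
Then $\cR$ is its part of nonnegative degree in $z$. Indeed, $Z$ is generated by the $u_iv_j$, and $\cL$ by $u_1,u_2$, as one checks modulo $c$. We have $u_2v_1-u_1v_2=2c$, and $\cX_0$ is the minimal resolution of $\C^2/\pm1$.

Let $\ft^\bullet$ be the set of $y\in\ft$ lying on at most one root hyperplane. Over $\ft^\bullet/W$, the algebra $\cR$ is described by Lemma \ref{lem:local} and \eqref{eq:rank1}. As $Z$ is flat over $\C[y]^W$, a reflexive $Z$-module is determined by its restriction over $\ft^\bullet/W$. This has two consequences.

First, for $f\in\cR_d$, the function $\bar f:=f|_{c=0,\,z=1}$ belongs to $I^{(d)}$.

Second, $\cR$ is closed under the Poisson bracket on $K[z]$ given in orthonormal coordinates by $\{x_i,y_j\}=\delta_{ij}$ and $\{z,c\}=z$, the other brackets of coordinates being zero. Indeed, in rank one $\{u_2,v_1\}=\{v_2,u_1\}=2$, and the other pairs of generators commute. The bracket has bidegree $(-1,-1)$. For $f\in\cR_d$ of bidegree $(i,j)$,
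\begin{equation}\label{eq:brackets}
\{f,c\}=d\cdot f,\qquad \{f,\eu\}=(i-j)f .
\end{equation}

\subsection{The fibers of the family}
Let $D_\alpha$ be the divisor over $V$ obtained by blowing up $V^{s_\alpha}$, and put $D:=\sum_{\alpha>0}D_\alpha$.

\begin{Proposition}\label{prop:family}
\begin{enumerate}
\item The algebra $\cR$ is finitely generated. The map $\cX_1\to\cZ_1$ is an isomorphism of klt varieties.
\item We have $\cX_0\cong X$. The map $X\to V/W$ is crepant, and $X$ is terminal.
\item Suppose that $f_1,\dots,f_n\in\cR_d$ have no common zero on $X$, and put $\fa:=(\bar f_1,\dots,\bar f_n)\subset A$. Then $\fa\cO_Y=\cO_Y(-dD)$ is invertible, and $\overline{\fa^k}=I^{(dk)}$ for all $k\geq 1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $\cZ_0=V/W$ is klt, the pair $(\cZ,\cZ_0)$ is plt near $\cZ_0$ by inversion of adjunction \cite[5.50]{KM}. By scaling, it is plt everywhere. On a klt variety, the divisorial algebra of any Weil divisor is finitely generated \cite{BCHM}. So $\cR$ is finitely generated, and $\cX\to\cZ$ is small \cite[6.2]{KM}. Hence $\cX_0$ is a prime divisor and $(\cX,\cX_0)$ is plt. Note also that $x$-scaling identifies $\cX\smallsetminus\cX_0$ with $\cX_1\times\C^*$.

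In rank one, $\langle x,dy\rangle-c\,dz/z=\frac12(v_2\,du_1+u_2\,dv_1)$. In any rank, this form therefore defines an algebraic connection on $\cL$ over the part of $\cZ_1$ above $\ft^\bullet/W$. So an ample line bundle $\cO(k)$ on $\cX_1$ has a connection outside codimension two. On a klt variety, $1$-forms defined outside codimension two extend to any resolution \cite[Theorem 1.4]{GKKP}. The pullback of $\cO(k)$ to a resolution thus has a regular connection, and has degree zero on every complete curve. So $\cX_1$ contains no complete curve, which proves (1).

The divisor $\cX_0$ is normal \cite[5.51]{KM}, and it is crepant over $V/W$ by adjunction. By \cite{IR}, the crepant exceptional divisors over $V/W$ correspond to the conjugacy classes of age one. These are the classes of reflections, and the divisors are the images of the $D_\alpha$. They all appear on $\cX_0$, by the rank one computation. Hence $\cX_0$ is terminal.

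Let $Y'$ be the normalization of $\cX_0$ in $\C(V)$. The exceptional divisors of $Y'\to V$ are exactly the $D_\alpha$, so $\Gamma(Y',\cO(-kD))=I^{(k)}$. In the situation of (3), the function $\bar f_i$ generates $\fa\cO_{Y'}$ wherever $f_i\neq0$. Over $\ft^\bullet$ this invertible ideal is $\cO(-dD)$, by \eqref{eq:rank1}. Every prime divisor of $Y'$ meets the preimage of $\ft^\bullet$, so $\fa\cO_{Y'}=\cO(-dD)$. Therefore $\overline{\fa^k}=\Gamma(Y',\fa^k\cO_{Y'})=I^{(dk)}$.

Such $f_i$ exist when $d$ is sufficiently divisible. So $-D$ is $\Q$-Cartier and ample, whence $Y'=Y$ and $\cX_0=X$.
\end{proof}

\section{Weights at the fixed points}\label{sec:fixed}

In this section $\ft^W=0$, and $W$ may be reducible.

\subsection{Limits}
Since $\cX$ is projective over $\cZ$, each $m\in\cX$ has a limit $\lim m\in X$ under $x$-scaling as $t\to0$. Let $p\in X$, and let $f\in\cR_d$, $d>0$, have bidegree $(i,j)$ and satisfy $f(p)\neq0$. If $p$ is fixed by $x$-scaling, then $\sa(p):=i/d$ is independent of $f$. If $p$ is fixed by $\TT$, then $\sa'(p):=j/d$ is also independent of $f$, and we call $(\sa(p),\sa'(p))$ the \emph{weight} of $p$.

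The Euler fixed points of $\cZ_1$ form the finite set $\{\sx=0\}\cap\{y=0\}$. Each connected component of $\{\sx=0\}\subset\cZ_1$ is contracted by the Euler action to one of these points. The same holds for $\{y=0\}\subset \cZ_1$ and the inverse action. Let $C_q$ be the connected component of $\{y=0\}$ containing the fixed point $q$.

For bihomogeneous $f\in\cR_d$ with $d>0$, put $\cX_f:=\{f\neq0\}$ and $\cX_f^+:=\{m:\lim m\in\cX_f\}$. The second set is the closed subset of the affine variety $\cX_f$ on which all functions of negative $x$-degree vanish. The map $\lim$ is a morphism on $\cX_f^+$. The derivation
\[
\partial_f:=\frac1{d\cdot f}\{f,-\}
\]
of $\cO(\cX_f)$ has bidegree $(-1,-1)$, and $\partial_f(c)=1$. It preserves the ideal generated by the functions of negative $x$-degree. On the quotient it is locally nilpotent and kills the functions of $x$-degree zero. Its flow at time one is therefore an isomorphism
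\begin{equation}\label{eq:flow}
\exp\partial_f:\ \cX_f^+\cap X\ \xrightarrow{\ \sim\ }\ \cX_f^+\cap\cX_1 ,
\end{equation}
which preserves $\lim$ and commutes with the Euler action.

\begin{Proposition}\label{prop:limits}
The map $q\mapsto\lim q$ is a bijection from the Euler fixed points of $\cZ_1$ to $X^\TT$. Every point of $C_q$ has limit $p:=\lim q$, and $\eu(q)=\sa(p)-\sa'(p)$. Moreover, every Euler fixed point of $X$ is $\TT$-fixed, and the fiber of $X\to V/W$ over $0$ has dimension at most $r$.
\end{Proposition}

\begin{proof}
Let $p\in X\cap\{y=0\}$ be fixed by $x$-scaling. The set $\lim^{-1}(p)\cap X$ is a cone. By \eqref{eq:flow}, the set $\lim^{-1}(p)\cap\cX_1$ is nonempty and connected. It therefore lies in a single $C_q$, on which $\eu$ is constant.

Let $f\in\cR_d$ have bidegree $(i,j)$ and satisfy $f(p)\ne0$. By \eqref{eq:brackets},
\[
\eu(q)=\eu\big((\exp\partial_f)(p)\big)=(i-j)/d.
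\]
Thus $j/d$ is independent of $f$, so $p$ is $\TT$-fixed. Then $(\exp\partial_f)(p)$ is an Euler fixed point of $C_q$, so it equals $q$, and $p=\lim q$. This applies to all $p\in X^\TT$ and to the limits of all points of $\{y=0\}$. The first two sentences follow.

The fiber of $X$ over $0$ is covered by the finitely many cones $\lim^{-1}(p)\cap X$ with $p\in X^\TT$. By \eqref{eq:flow}, each is isomorphic to some $C_q$, compatibly with the Euler action. The variety $C_q$ is finite over $\Spec\C[\sx]^W$ and has one fixed point. This gives the last sentence.
\end{proof}

\subsection{Verma modules}
In this subsection $c=1$. The Verma module $M(\tau)=\C[y]\otimes\tau$ is induced from $\tau\in \Irr W$, with the $\sx_\xi$ acting on $\tau$ by zero. Over $\ft_\reg$, the function $\langle x,\xi\rangle\in K$ acts on it by the Gaudin operator (see \cite{BR})
\[
G_\xi(y)=-\sum_{\alpha>0}\frac{\alpha(\xi)}{\alpha(y)}\,\tau(s_\alpha).
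\]
Write $\Gamma_\tau(f)=f(G(y),y)$ for the action of $f\in K$. If $f\in Z$ has Euler degree $n$, then $\Gamma_\tau(f)$ is a $W$-equivariant polynomial map $\ft\to\End\tau$ of degree $n$. It vanishes for $n<0$ and is a scalar for $n=0$.

Consequently the support $\Lambda_\tau\subset\cZ_1$ of $M(\tau)$ is contracted by the Euler action to a single point $q_\tau$. It has dimension $r$, because $M(\tau)$ is free of finite rank over $\C[y]^W$. Put $p_\tau:=\lim q_\tau$. Let $\omega(\tau)$ be the scalar by which $\sum_{\alpha>0} s_\alpha$ acts on $\tau$. Then $\Gamma_\tau(\eu)=-\omega(\tau)$, so
\begin{equation}\label{eq:omega}
\sa'(p_\tau)-\sa(p_\tau)=\omega(\tau).
\end{equation}
The top degree part of $M(\tau)/\C[y]^W_+M(\tau)$ is a copy of $\tau^\dagger$ killed by $y$. So the Fourier automorphism sends $q_\tau$ to $q_{\tau^\dagger}$, and
\begin{equation}\label{eq:fourier}
\sa'(p_\tau)=\sa(p_{\tau^\dagger}).
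\end{equation}

The uniqueness assertion in the next lemma is due to Bonnaf\'e and Rouquier \cite{BR}.

\begin{Lemma}\label{lem:verma}
We have $\{\sx=0\}=\bigcup_\tau\Lambda_\tau$. For each Euler fixed point $q\in\cZ_1$, the set $\{\tau:q_\tau=q\}$ has a unique member $E$ with minimal $b_E$. There is a surjection of $H$-modules $\phi_E:P\to M(E)$ with the following properties.
\begin{enumerate}
\item It sends Euler degree $n$ to degree $n+b_E$. On the elements $g(\sx)\cdot1$ with $g$ homogeneous of degree $b_E$, it is the projection onto the $E$-isotypic component, which it identifies with $1\otimes E$.
\item A section $f\in\cL$ vanishes identically on $\Lambda_E$ if and only if $\phi_E(f)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathsf C$ be the coinvariant algebra of $\C[\sx]$. The module $P/\C[\sx]^W_+P=\C[y]\otimes\mathsf C$ has support $\{\sx=0\}$. Its submodules $\C[y]\otimes\mathsf C_{\ge k}$ form a filtration with quotients $M(\mathsf C_k)$. This proves the first claim.

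Take the direct summand supported on the connected component of $\{\sx=0\}$ that contains $q$. Its top nonzero filtration quotient is $M(E)$. Here $k$ is the least $b_\tau$ with $q_\tau=q$, and $E$ is the sum of the constituents $\tau$ of $\mathsf C_k$ with $q_\tau=q$. We obtain a surjection $\phi_E:P\to M(E)$, so $M(E)^W$ is a cyclic $Z$-module. Each irreducible summand of $E$ gives a direct summand of $M(E)^W$ whose support contains $q$. So $E$ is irreducible, and (1) follows.

Over $\ft_\reg$, the map $\phi_E$ identifies $M(E)$ with the ring $K/\ker\Gamma_E$. This ring is reduced, since for real regular $y$ the $G_\xi(y)$ are commuting real symmetric matrices. Its spectrum has dense image in $\Lambda_E$, since $M(E)$ is torsion-free over $\C[y]^W$. This proves (2).
\end{proof}

Now let $b\in\ft$ have stabilizer $L$. Write $\ft=\ft_L\oplus\fz$ with $\fz=\ft^L$, and let $\cX_L$ be the family attached to $(L,\ft_L)$. By Lemma \ref{lem:local}, the fiber of $\cX\to\ft/W$ over $b$ is
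\[
(\cX_L\cap\{y=0\})\times\fz ,
\]
compatibly with $x$-scaling and with the sheaves $\cO(d)$. For $\sigma\in\Irr L$, let $p_{\sigma,b}\in X$ be the point $(p_\sigma,0)$ of this fiber. It is fixed by $x$-scaling, and $\sa(p_{\sigma,b})=\sa(p_\sigma)$.

\begin{Lemma}\label{lem:restrict}
The variety $\Lambda_\tau$ contains a point with limit $p_{\sigma,b}$ if and only if $\tau|_L$ has a constituent $\sigma'$ with $q_{\sigma'}=q_\sigma$.
\end{Lemma}

\begin{proof}
The Dunkl operators of $(L,\ft)$ preserve $\cO(\ft^\circ)\otimes\tau$. So the center of the Cherednik algebra of $(L,\ft)$ acts on the fiber $\tau$ at $b$, and this action commutes with $L$. The points of $\Lambda_\tau$ over $b$ are its joint eigenvalues. They have the form $(m,x_0)$, with $m\in\{y=0\}\subset\cX_{L,1}$ and $x_0\in\fz$.

Let $f$ be a central element for $(L,\ft_L)$ of Euler degree zero, and let $u\in\ft_L$ be regular for $L$. Then
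\[
\Gamma_\tau(f)(b)=\lim_{t\to0}f\big(G(b+tu),tu\big)=\lim_{t\to0}f\big(tG(b+tu),u\big).
\]
The operators $tG(b+tu)$ tend to the Gaudin operators of $L$ at $u$. So $\Gamma_\tau(f)(b)$ acts on the $\sigma'$-isotypic component of $\tau$ by the scalar $f(q_{\sigma'})$.

Functions of Euler degree zero are constant on the components $C_q$ and separate them. Hence the eigenvalues on the $\sigma'$-isotypic component have $m\in C_{q_{\sigma'}}$. By Proposition \ref{prop:limits}, their limit is $p_{\sigma',b}$.
\end{proof}

\subsection{Lusztig's $a$-function}
We recall some facts from \cite[Chapters 4, 5]{Lu} and \cite[\S6.5]{GP}.
\begin{itemize}
\item If $L$ is parabolic and $\sigma$ occurs in $\tau|_L$, then $a_\tau\geq a_\sigma$. We write $\sigma\rightsquigarrow\tau$ if equality holds and $L\ne W$.
\item If $W\neq1$, then for each $\tau$ there is a $\sigma$ with $\sigma\rightsquigarrow\tau$ or $\sigma\rightsquigarrow\tau^\dagger$.
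\item Families are the classes of the equivalence relation generated as follows. If $\sigma_1,\sigma_2$ lie in one family of $L$ and $\sigma_i\rightsquigarrow\tau_i$, then $\tau_1\sim\tau_2$ and $\tau_1^\dagger\sim\tau_2^\dagger$. Families are in bijection with two-sided cells.
\item The function $a$ is constant on families, and $a_{\tau^\dagger}-a_\tau=\omega(\tau)$.
\item We have $a_\tau\le b_\tau$. Equality holds for exactly one member of each family, the special one.
\end{itemize}

The following description is the one predicted in \cite{GM} and \cite[Conjecture 6.4]{K2}. We need it in all types, together with the weights, so we include a proof. The induction imitates Geck's recursive characterization of the $a$-function \cite{Ge}.

\begin{Proposition}\label{prop:weights}
The point $p_\tau$ has weight $(a_\tau,a_{\tau^\dagger})$. The fibers of the surjection $\Irr W\to X^\TT$, $\tau\mapsto p_\tau$, are the families.
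\end{Proposition}

\begin{proof}
We argue by induction on the rank, the case $W=1$ being trivial. Note that a bihomogeneous section which is nonzero at $p_\tau$ is nowhere zero on $\Lambda_\tau$.

\emph{Step 1: $\sa(p_\tau)\ge a_\tau$ for all $\tau$.} By \eqref{eq:omega} and \eqref{eq:fourier}, the difference $\sa(p_\tau)-a_\tau$ does not change when $\tau$ is replaced by $\tau^\dagger$. So we may assume $\sigma\rightsquigarrow\tau$. Fix $b$ with stabilizer $L$. Lemma \ref{lem:restrict} gives $m\in\Lambda_\tau$ with $\lim m=p_{\sigma,b}$.

Choose bihomogeneous $f_0,f_1$ in the same $\cR_d$ with $f_0(p_\tau)\ne0$ and $f_1(p_{\sigma,b})\neq0$. The function $f_0/f_1$ is nonzero at $m\in\cX_{f_1}^+$, so its $x$-degree is nonnegative. Hence $\sa(p_\tau)\ge\sa(p_\sigma)=a_\sigma=a_\tau$.

\emph{Step 2: if $\sigma\rightsquigarrow\tau$, then $p_\tau$ is the limit $p$ of $p_{\sigma,b}$ under the Euler action.} This limit exists and is $\TT$-fixed, because the Euler action on $p_{\sigma,b}$ agrees with the scaling of $y$. Let $f$ be bihomogeneous with $f(p)\neq0$. Then $f(p_{\sigma,b})\ne0$, so $\sa(p)=a_\sigma$.

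The point $m':=(\exp\partial_f)(p_{\sigma,b})$ has Euler limit $(\exp\partial_f)(p)$. So $m'$ lies in $\{\sx=0\}$, hence in some $\Lambda_\rho$, and $p_\rho=p$. Since $\lim m'=p_{\sigma,b}$, Lemma \ref{lem:restrict} and the induction hypothesis show that $\rho|_L$ contains some $\sigma'$ in the family of $\sigma$. By Step 1, $a_\rho\le\sa(p)=a_{\sigma'}$. Thus $\sigma'\rightsquigarrow\rho$. So $\rho$ and $\tau$ lie in one family, and $\omega(\rho)=\omega(\tau)$.

Take $m$ and $f_0$ as in Step 1. After passing to powers, $f$ and $f_0$ lie in the same $\cR_d$. By \eqref{eq:omega}, the function $f/f_0$ has Euler degree zero, so it is constant on $\Lambda_\tau$. It is nonzero at $m$, so $q_\tau\in\cX_f$. The closed $\TT$-stable subset $\cX_f^+\subset\cX_f$ contains $m$, and hence contains its Euler limit $q_\tau$. As $\lim$ is an equivariant morphism on $\cX_f^+$, we get $\lim q_\tau=p$.

\emph{Step 3.} Step 2 and the Fourier automorphism give the weight of $p_\tau$. They also show that $\tau\mapsto p_\tau$ is constant on families. If $E$ is special and $p_\tau=p_E$, then $b_\tau\ge a_\tau=a_E=b_E$. By the uniqueness in Lemma \ref{lem:verma}, each fiber contains only one special representation.
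\end{proof}

In particular, the representations $E$ of Lemma \ref{lem:verma} are the special ones.

\section{Base points}\label{sec:base}

In this section $W$ acts irreducibly on $\ft$.

\subsection{The special alternants}
For a special representation $E$, lift $S_E$ to a subspace $\widetilde S_E\subset\cL$ by
\[
\sum g_i(x)g_i'(y)\longmapsto\sum g_i'(y)\,g_i(\sx)\cdot1 .
\]
This subspace has bidegree $(b_E,b_{E^\dagger})$. By Lemma \ref{lem:verma}(1), we have an isomorphism
\begin{equation}\label{eq:phi}
\phi_E:\ \widetilde S_E\ \xrightarrow{\ \sim\ }\ \big(\C[y]_{b_{E^\dagger}}\otimes E\big)^{\sign}\ne0 .
\end{equation}

\begin{Proposition}\label{prop:special}
\begin{enumerate}
\item If $E$ is not exceptional, then the generator of $\widetilde S_E$ is nonzero at $p_E$.
\item If $F\neq E$ is special and $b_F=b_E$, then $\widetilde S_E$ vanishes at $p_F$.
\end{enumerate}
\end{Proposition}

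\begin{proof}
Let $f$ generate $\widetilde S_E$, and let $f_0\in\cR_d$ be bihomogeneous and nonzero at $p_E$. Since $E$ and $E^\dagger$ are special, the bidegree of $f$ is the weight of $p_E$. So $f^d/f_0$ is $\TT$-invariant. By \eqref{eq:phi} and Lemma \ref{lem:verma}(2), it is nonzero at some point of $\Lambda_E$. The closure of the $\TT$-orbit of that point contains $p_E$, which proves (1).

In (2), Lemma \ref{lem:verma}(1) gives $\phi_F(\widetilde S_E)=0$. So $\widetilde S_E$ vanishes at $q_F$, and hence at $p_F$.
\end{proof}

\subsection{The exceptional families}\label{ssec:exc}
Let $E$ be exceptional, and put $(a,a'):=(a_E,a_{E^\dagger})$, $p:=p_E$ and $q:=q_E$. We use the following data from \cite[Chapter 4]{Lu}. The pair $(a,a')$ is $(11,11)$ in type $E_7$, and $(11,26)$ or $(26,11)$ in type $E_8$. The family of $E$ has two members, and $b_{E^\dagger}=a'+1$. The special member of the family of $E^\dagger$ is again exceptional.

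\begin{Proposition}\label{prop:exc}
Every element of $\cL$ vanishes at $p$. However, there are $f\in\widetilde S_E$, and $f'\in\cL$ of bidegree $(a+1,a')$, such that $\{f,f'\}\in\cR_2$ is nonzero at $p$.
\end{Proposition}

\begin{proof}
The element $-1\in W$ acts on bidegree $(i,j)$ by $(-1)^{i+j}$. Since $\widetilde S_E\neq0$ has bidegree $(a,a'+1)$, all Euler degrees in $\cL$ are congruent to $a'-a+1$ modulo $2$. A bihomogeneous element of $\cL$ which is nonzero at $p$ or at $q$ would have Euler degree $a'-a$. So $\cL$ vanishes at both points. In particular, $\cL$ is not free at $q$.

\emph{Step 1: a smooth double cover.} Let $B$ be the completed local ring of $\cZ_1$ at $q$, and let a hat denote $-\otimes_ZB$. The simple modules of $\hat H=\End_B\hat P$ are the heads of the baby Verma modules $M(\tau)/\C[y]_+^WM(\tau)$ with $q_\tau=q$ \cite{Go}. There are two of them. So $\hat P$ has two isomorphism classes of indecomposable summands, and these must be $B$ and $\hat\cL$.

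By Proposition \ref{prop:family}(1), the sheaf $\cL$ is $\Q$-Cartier on the klt variety $\cZ_1$. Its reflexive powers are therefore Cohen--Macaulay \cite[5.25]{KM}. So $\Hom_B(\hat P,\hat\cL^{[2]})$, being a sum of copies of $\hat\cL^{[2]}$ and $\hat\cL$, is maximal Cohen--Macaulay.

The algebra $H/(c-1)$ is a filtered deformation of $A\rtimes W$. Hence the order $\hat H$ has global dimension $2r=\dim B$. Over such an order, maximal Cohen--Macaulay modules are projective \cite[Proposition 2.17]{IW}. Thus $\hat\cL^{[2]}$ is a summand of a sum of copies of $\hat P$. It is not isomorphic to $\hat\cL$, because $\hat\cL$ is not free. So it is free.

Choose a bihomogeneous $g\in\cR_2$ with $g(q)\neq0$, and adjoin a square root $\theta$ of $g$. The part of degree zero in $z$ of the Poisson algebra $\cR[\theta^{\pm1}]$ defines a double cover of $\cX_g$. Let $U$ be its fiber over $c=1$. It has a single point $\tilde q$ over $q$, with completed local ring $\tilde B=B\oplus\hat\cL\theta^{-1}$.

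The cover is \'etale in codimension one, so $\tilde B\rtimes\Z/2=\End_B\tilde B$. This algebra is Morita equivalent to $\hat H$, so it has finite global dimension. Hence $U$ is smooth at $\tilde q$. By \eqref{eq:rank1}, its Poisson structure is nondegenerate in codimension one. It is therefore nondegenerate at $\tilde q$.

\emph{Step 2: the cotangent space.} The part of $T^*_{\tilde q}U$ that is odd under the deck transformation is $N=(\cL/\fm_q\cL)\theta^{-1}$. Let $N_k$ be its component of Euler degree $k$, where $\theta$ has Euler degree $a'-a$. The Poisson bracket pairs $N_1$ perfectly with $N_{-1}$.

The attracting set of $\tilde q$ for the Euler action is an affine space. Its tangent space is isotropic, so its dimension is at most $r$. It contains the preimage of $\Lambda_E$, and so equals that preimage. Consequently, a function of Euler degree one has nonzero differential at $\tilde q$ if and only if it is not identically zero over $\Lambda_E$.

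By Lemma \ref{lem:verma}, the map $\phi_E$ thus identifies $N_1$ with $(\C[y]_{a'+1}\otimes E)^{\sign}$. By \eqref{eq:phi}, the space $N_1$ is nonzero and is spanned by $\widetilde S_E\theta^{-1}$. Apply this to the family of $E^\dagger$ and use the Fourier automorphism. It follows that $N_{-1}$ is spanned by elements $f'/\theta$ with $f'$ of bidegree $(a+1,a')$.

\emph{Step 3.} Choose $f\in\widetilde S_E$ and $f'$ as above with $\{f/\theta,f'/\theta\}(\tilde q)\ne0$. Both $f/\theta$ and $f'/\theta$ vanish at $\tilde q$. By the Leibniz rule, this number equals $(\{f,f'\}/g)(q)$. So $\{f,f'\}$ is nonzero at $q$. Its bidegree is
\[
(a,a'+1)+(a+1,a')-(1,1)=(2a,2a'),
\]
which is twice the weight of $p$. As in the proof of Proposition \ref{prop:special}, it is nonzero at $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}
By Remark \ref{rem:prod}, we may assume that $W$ acts irreducibly. A nonempty closed $\TT$-stable subset of $X$ contains a $\TT$-fixed point. So Propositions \ref{prop:weights}, \ref{prop:special} and \ref{prop:exc} show that $\cR_2$ has no base points on $X$.

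An $s_\alpha$-invariant function that vanishes on $V^{s_\alpha}$ vanishes there to order two. Hence
\[
\{\bar f:f\in\cR_2\}\subseteq I^W\subseteq I^{(2)}.
\]
Proposition \ref{prop:family}(3) now gives $\overline{(I^W)^dA}=I^{(2d)}$.

For $f\in\cR_2$ and $g\in I^W$, the ratio $g/\bar f$ is invariant, and it is regular on the part of $Y$ where $f\ne0$. So $I^W\cO_X$ is the ample line bundle $\cO_X(2)$. The normal variety $X$ is therefore finite and birational over the blow-up of $I^W$. It is crepant and terminal by Proposition \ref{prop:family}(2).

If $W$ is simply laced, then $X\to V/W$ has a single exceptional prime divisor, and this divisor is $\Q$-Cartier. Since $V/W$ is $\Q$-factorial, so is $X$. \qed

\subsection{Proof of Theorem \ref{thm:alt}}
Assume (a). By Proposition \ref{prop:special}(1), the lifts of the $\Delta_E$ have no common zero on $X$. Proposition \ref{prop:family}(3) gives (b) in its stronger form, and (b) implies (c). The ample sheaf $\cO_X(1)$ is generated by alternants, so $X\to X_{\sign}$ is finite and birational.

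By Proposition \ref{prop:limits}, the $\C^*$-fixed points of $X_{\sign}$ are then the images of the $p_E$. If $p_E$ and $p_F$ have the same image, they have the same weight, and Proposition \ref{prop:special} gives $E=F$. This proves (d).

From now on $W$ has type $E_7$ or $E_8$, and we use the notation of Section \ref{ssec:exc}.

\subsubsection*{Failure of \textup{(c)}}
Suppose that $I^{(2)}=\overline{I^2}$. The sheaf $I^{(2)}\cO_Y=\cO_Y(-2D)$ is invertible, so it equals $I^2\cO_Y$. Hence $I\cO_Y=\cO_Y(-D)$ is a $W$-equivariant line bundle.

The fiber of $Y$ over $v\in V$ is the zero fiber for the stabilizer $W_v$. By Proposition \ref{prop:limits}, the part of $Y$ over the points whose stabilizer has rank $k$ thus has codimension at least $k$. Each irreducible component of $Y_\alpha:=\{\alpha(x)=\alpha(y)=0\}\subset Y$ has codimension at most two. So its general point lies over a point whose stabilizer has rank at most two.

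Near such points $I^{(d)}=I_{\sign}^d$ for all $d$, by Lemmas \ref{lem:stab} and \ref{lem:rank2} below. There $Y$ is embedded in $V\times\mathbb P^n$ by alternants, and $W$ acts trivially on $\mathbb P^n$. It follows that $s_\alpha$ fixes $Y_\alpha$ pointwise and acts by $-1$ on $\cO_Y(-D)|_{Y_\alpha}$.

A point of $Y$ above $p$ lies in every $Y_\alpha$. So it is fixed by $W$, and the fiber of $I\cO_Y$ there is the sign representation. This fiber is then generated by an alternant. Every alternant lifts to $\cL$, so this contradicts Proposition \ref{prop:exc}. Thus (c) fails, and so does (b).

\subsubsection*{Failure of \textup{(d)}}
As above, the points $p_F$ with $F$ special and not exceptional have distinct images in $X_{\sign}$. We find two more fixed points for each exceptional family.

Take $f,f'$ as in Proposition \ref{prop:exc}, put $\partial:=\{f',-\}$, and lift $p$ to a point $\hat p$ of $\Spec\cR$. Consider the ring homomorphism
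\[
\cR\to\C[[t]],\qquad g\longmapsto\sum_{k\ge0}(\partial^kg)(\hat p)\,t^k/k! .
\]
It kills $c$, because $\partial c=f'$, $\partial^2c=0$ and $f'(\hat p)=0$. So it defines an arc in $X$.

For bihomogeneous $g\in\cL$, the coefficient of $t^k$ vanishes unless $g$ has bidegree $(a,a'+k)$. The constant term always vanishes, and the coefficient of $t$ is nonzero for $g=f$. The image of the arc in $X_{\sign}$ therefore tends to a $\TT$-fixed point of weight $(a,a'+1)$ at which $\bar f\ne0$. By Proposition \ref{prop:special}(2), this point is not the image of any of the $p_F$ above.

Its Fourier transform has the same property, and has weight $(a'+1,a)$. The weights so obtained are $(11,12),(12,11)$ in type $E_7$, and $(11,27),(27,11),(26,12),(12,26)$ in type $E_8$. They are distinct, so $X_{\sign}$ has more fixed points than $W$ has two-sided cells. \qed

\section{Equality of the two ideals}\label{sec:equal}

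\subsection{Stabilizers and rank two}

\begin{Lemma}\label{lem:stab}
In the local ring of $v\in V$, the ideals $I^{(d)}$ and $I_{\sign}$ coincide with their analogues for the stabilizer $W_v$.
\end{Lemma}

\begin{proof}
This is clear for $I^{(d)}$, and every $W$-alternant is a $W_v$-alternant. Conversely, let $f$ be a $W_v$-alternant and let $n\geq 1$. Choose a $W_v$-invariant $g$ that is $1$ to order $n$ at $v$, and $0$ to order $n$ at the other points of $Wv$. The antisymmetrization of $fg$ is congruent to $|W_v|f$ modulo $\fm_v^n$. Now apply Krull's intersection theorem.
\end{proof}

The next lemma is close to the computations in \cite[\S3]{BBFJLS}.

\begin{Lemma}\label{lem:rank2}
If $W$ has rank at most two, then $I^{(d)}=I_{\sign}^d$ for all $d$.
\end{Lemma}

\begin{proof}
Rank one is clear, so let $W$ be dihedral of order $2m\geq4$. We can write $V$ as the set of pairs $u,v\in\C^2$, with the reflections fixing the planes $u=\zeta v$, $\zeta^m=1$. The polynomial $\delta=u_1v_2-u_2v_1$ is an alternant, and so is $g(u)-g(v)$ for every binary form $g$ of degree $m$.

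The substitution $u=\lambda w$, $v=\mu w$ identifies $A/\delta$ with $\bigoplus_k\C[\lambda,\mu]_k\otimes\C[w]_k$. The image of $I^{(d)}$ consists of multiples of $(\lambda^m-\mu^m)^d$, and all such multiples lie in the image of $I_{\sign}^d$. Since $\delta$ vanishes to order one on each plane, $I^{(d)}=I_{\sign}^d+\delta I^{(d-1)}$. The lemma follows by induction on $d$.
\end{proof}

\subsection{Types $B_3$ and $D_5$}
In types $B_n$ and $D_n$, a point of $V$ is a tuple of points $p_i=(x_i,y_i)\in\C^2$. For polynomials $\varphi_1,\dots,\varphi_k$ in two auxiliary variables $x,y$, with coefficients in $A$, put
\[
[\varphi_1,\dots,\varphi_k]_{i_1\dots i_k}:=\det\big(\varphi_a(p_{i_b})\big)_{a,b}.
\]
We omit the subscript when it is $1\dots n$. The alternants of type $D_n$ are spanned by the $[\varphi_1,\dots,\varphi_n]$ in which the $\varphi_a$ are monomials, all of even degree or all of odd degree. In type $B_n$ only the odd ones occur.

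In type $B_3$, the polynomial $[x^2,xy,y^2]$ lies in $I$, has degree $6$, and is even in each $p_i$. Alternants have degree at least $5$ and are odd in each $p_i$. So a nonzero element of $I_{\sign}$ that is even in each $p_i$ has degree at least $8$. This recovers Kivinen's inequality $I\ne I_{\sign}$.

In type $D_5$, consider
\[
f:=\big[\,x(x^2-x_5^2),\ y(x^2-x_5^2),\ x(y^2-y_5^2),\ y(y^2-y_5^2)\,\big]_{1234}.
\]
It vanishes whenever $p_i=\pm p_j$, so $f\in I$. It has degree $12$, is odd in $p_1,\dots,p_4$, and is even in $p_5$.

Suppose that $f\in I_{\sign}$, and write $f$ in terms of alternants with multipliers of matching degree and parity. An even alternant has degree at least $0+2+2+2+4=10$, and its multiplier has degree at least $4$. So even alternants do not occur. The multiplier of an odd alternant is odd in $p_5$, so $f$ vanishes at $p_5=0$. But there $f=[x^3,x^2y,xy^2,y^3]_{1234}\ne0$. Hence $I\ne I_{\sign}$.

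\subsection{Type $D_4$}
Put $h=xy$ and $h_i=x_iy_i$. For $\lambda\in\Z^4$, let
\[
e_\lambda:=\prod_i x_i^{\max(\lambda_i,0)}y_i^{\max(-\lambda_i,0)}.
\]
These monomials form a basis of $A$ over $\C[h_1,\dots,h_4]$.

Let $\eta\in(-\frac14,\frac14)^4$ be such that $1,\eta_1,\dots,\eta_4$ are linearly independent over $\Q$. The numbers $\|\lambda+\eta\|$ well-order the exponents $\lambda$, and leading terms refer to this order. For $u=\lambda+\eta$, call a pair $i<j$ \emph{close} if $|u_i-u_j|<2$, and put
\[
m_u:=e_\lambda\prod_{ij\text{ close}}(h_i-h_j).
\]

\begin{Lemma}\label{lem:leading}
\begin{enumerate}
\item If $f\in I$ has leading exponent $\lambda$, then its leading term is a $\C[h_1,\dots,h_4]$-multiple of $m_u$.
\item For every $\lambda$ there is $f_u\in I$ with leading term $m_u$, all of whose exponents $\nu$ satisfy $\nu+\eta\in\conv(S_4u)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
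(1) The ideal $I$ is stable under each sign change $p_i\mapsto-p_i$. So we may assume that all exponents of $f$ are congruent modulo $2$. On setting $p_i=p_j$, the leading term can cancel only against terms with exponent $\lambda+2k(\varepsilon_i-\varepsilon_j)$, $k\ne0$. If $ij$ is close, these exponents are larger than $\lambda$. So the leading coefficient vanishes at $h_i=h_j$.

(2) We use an affine Springer fiber, with a twist by Euler classes modeled on \cite{BFN}. Write $\lambda=2\kappa+\epsilon$ with $\epsilon\in\{0,1\}^4$, and put $\xi:=(\epsilon+\eta)/2$. Let $v_1,\dots,v_4$ be the standard basis of $\C((t))^4$, and let $L_\kappa$ be the lattice spanned by the $t^{\kappa_i}v_i$. Let $\mathbf I$ be the Iwahori subgroup that fixes, for each real $a$, the lattice spanned by the $t^kv_i$ with $k+\xi_i\ge a$. It fixes $M:=L_0$ and $M':=L_{-\epsilon}$.

Let $\gamma$ be a constant regular diagonal matrix, and put $\mathrm{Sp}:=\{L:t\gamma L\subset L\}$. We regard the $h_i$ as the equivariant parameters of the diagonal torus, and we use three known facts.
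\begin{itemize}
\item The cell $C:=\mathrm{Sp}\cap\mathbf IL_\kappa$ is an affine space. It has one tangent weight $\pm(h_i-h_j)$ for each pair with $|(\kappa+\xi)_i-(\kappa+\xi)_j|>1$, that is, for each pair that is not close \cite{GKM}.
\item If $L_{\kappa'}\in\overline C$, then $\kappa'+\xi\in\conv(S_4(\kappa+\xi))$. Indeed, each reflection step down the Bruhat order moves $\kappa+\xi$ along the segment joining it to one of its reflections.
\item Expand an equivariant homology class of $\mathrm{Sp}$ by localization, writing $\zeta^{\kappa'}$ for the class of $L_{\kappa'}$. After multiplication by $\prod_{i<j}(h_i-h_j)$, the result lies in the ideal $\bigcap_{i<j}(h_i-h_j,\zeta_i-\zeta_j)$ of $\C[h_i,\zeta_i^{\pm1}]$ \cite[Theorem 1.1]{K1}.
\end{itemize}

The spaces $M/(M\cap L)$ and $M'/(M'\cap L)$ form vector bundles on $C$. Choose an equivariant resolution $\widetilde C\to\overline C$, an isomorphism over $C$, on which they extend to quotient bundles of $M$ and $M'$. Let $\mathcal V$ be their sum. Push forward the Euler class of $\mathcal V$ and apply the third fact. We obtain an element $\sum g_{\kappa'}(h)\zeta^{\kappa'}$ of the ideal above.

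Over $L_{\kappa'}$, the bundle $\mathcal V$ surjects onto the constant bundle $M/(M\cap L_{\kappa'})\oplus M'/(M'\cap L_{\kappa'})$. The Euler class of the latter is $\prod h_i^{\max(\nu_i,0)}$, where $\nu=2\kappa'+\epsilon$. The denominators in the localization formula are coprime to the $h_i$, because scalar matrices act trivially on $\widetilde C$. So this monomial divides $g_{\kappa'}$.

Substitute $\zeta_i=y_i^{-2}$ and multiply by $y^{-\epsilon}$. Since $y^{-\nu}\prod h_i^{\max(\nu_i,0)}=e_\nu$, the result is a polynomial. It vanishes when $p_i=\pm p_j$, and its term of exponent $\lambda$ is $\pm m_u$.
\end{proof}

\begin{Proposition}\label{prop:D4}
In type $D_4$ we have $I=I_{\sign}$.
\end{Proposition}

\begin{proof}
Let $\fm\subset A$ be the ideal of the origin, and put $I':=I_{\sign}+\fm I$. By Nakayama's lemma, it suffices to show that $I/I'=0$. This is a finite-dimensional representation of $SL_2$, acting diagonally on the $p_i$. So it suffices to show that its weight spaces of weights $0$ and $1$ vanish.

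Fix $\eta$ with all $|\eta_i|<1/100$. By Lemma \ref{lem:leading}(1), it is enough to prove the following: \emph{if $\sum\lambda_i\in\{0,1\}$, then $\pm m_u$ is the leading term of an element of $I'$.} After permuting $\lambda$ and $\eta$ simultaneously, we may assume that $u_1>\dots>u_4$. Call a pair $i<j$ \emph{tight} if $\lambda_i-\lambda_j=2$ and $\eta_i>\eta_j$.

Suppose first that, for some $k$, we have $\lambda_k>\lambda_{k+1}$ and no pair $i\le k<j$ is tight. Put $\mu=(1^k,0^{4-k})$ if $\lambda_k>0$, and $\mu=(0^k,(-1)^{4-k})$ otherwise. Then $e_\lambda=e_\mu e_{\lambda-\mu}$. The vector
\[
u':=(\lambda-\mu)+(\eta+\mu/10)=u-\tfrac9{10}\mu
\]
is decreasing and has the same close pairs as $u$. Moreover, $\conv(S_4u')+\frac9{10}\mu\subseteq\conv(S_4u)$. So $e_\mu f_{u'}\in\fm I$ has leading term $m_u$.

We may now assume that every descent of $\lambda$ is spanned by a tight pair. The differences $d_k=\lambda_k-\lambda_{k+1}$ then lie in $\{0,1,2\}$, and after deleting zeros every $1$ is adjacent to another $1$. Also $\sum\lambda_i=4\lambda_4+d_1+2d_2+3d_3$. This leaves seven cases. In the first four, the element we give lies in $I_{\sign}$.

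\smallskip
(1) $\lambda=(0,0,0,0)$. Take $[1,h,h^2,h^3]$.

\smallskip
(2) $\lambda=(3,1,-1,-3)$. Here $\eta$ is decreasing and no pair is close. Take $[x^3,x,y,y^3]$.

\smallskip
(3) $\lambda=(1,1,-1,-1)$. Take $[xg_1,xg_2,y,yh]$, where $g_i=\prod_{j:\,\eta_j>\eta_i}(h-h_j)$. In a nonzero term, $xg_i$ is evaluated at some $p_j$ with $\eta_j\le\eta_i$. So the leading term is $\pm g_1(h_1)g_2(h_2)(h_3-h_4)e_\lambda=\pm m_u$.

\smallskip
(4) $\lambda=(2,0,0,-2)$. Here $\eta_1>\eta_3$, $\eta_2>\eta_3$ and $\eta_2>\eta_4$. The close pairs are $23$, and possibly $12$ and $34$. The monomials $x_a^2y_b^2$ with $a\ne b$ are ordered by $\eta_a-\eta_b$.

If at most one of $12$ and $34$ is close, take $[x^2g,1,h,y^2g']$. Here $g=h-h_2$ if $12$ is close, $g'=h-h_3$ if $34$ is close, and these factors are $1$ otherwise. If both are close, take
\[
[x^2(h-h_2)(h-h_4),1,h,y^2]-(x_1^2+x_3^2)\,[h^2,1,h,y^2].
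\]
For $a\neq b$, the coefficient of $x_a^2y_b^2$ vanishes unless $a\in\{1,3\}$ and $b\in\{2,4\}$. The leading monomial is thus $x_1^2y_4^2$, with coefficient $\pm(h_1-h_2)(h_2-h_3)(h_3-h_4)$.

\smallskip
(5) $\lambda=(2,1,0,-2)$. Here $\eta_1>\eta_3>\eta_4$, and the close pairs are $12$ and $23$. Take
\[
x_2\,[x^2(h-h_2),\ h-h_2,\ y^2-y_2^2]_{134}.
\]
The determinant lies in $I$, because its three functions have the same parity and vanish at $\pm p_2$.

\smallskip
(6) $\lambda=(1,1,0,-1)$. Here $\eta_1>\eta_2$ and $\eta_1>\eta_4$. The close pairs are $12$, $13$, $23$, $34$, and possibly $24$. Put $g_1=h-h_3$ and $g_2=(h-h_1)(h-h_3)$, with an extra factor $h-h_4$ in $g_2$ if $24$ is close. Then $f=[xg_1,xg_2,y(h-h_3)]_{124}$ has leading term $\pm m_u$. The identity
\begin{equation}\label{eq:identity}
y(h-h_3)=x(y^2-y_3^2)-y_3(yx_3-xy_3)
\end{equation}
gives
\[
f=x_1x_2x_4\,[g_1,g_2,y^2-y_3^2]_{124}-y_3\,[xg_1,xg_2,yx_3-xy_3]_{124}.
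\]
Both determinants lie in $I$, as in case (5). So $f\in\fm I$.

\smallskip
(7) $\lambda=(1,0,0,-1)$. Here $\eta_1>\eta_4$, and all pairs except $14$ are close. Put $g=\prod_{i\ne2}(h_i-h_2)$. Then $g\,[x(h-h_3),y(h-h_3)]_{14}$ has leading term $\pm m_u$. By \eqref{eq:identity}, it equals
\[
x_1x_4\cdot g\,[h-h_3,\,y^2-y_3^2]_{14}-y_3\cdot g\,[x(h-h_3),\,yx_3-xy_3]_{14},
\]
which lies in $\fm I$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:equal} and Corollary \ref{cor:group}}
The equality $I=I_{\sign}$ holds in type $A$ by \cite{Ha}, in rank two by Lemma \ref{lem:rank2}, and in type $D_4$ by Proposition \ref{prop:D4}. Every other irreducible Weyl group has a parabolic subgroup of type $B_3$ or $D_5$. For such a group the equality fails, by Lemma \ref{lem:stab}. This proves Theorem \ref{thm:equal}.

For the corollary, let $(t,\xi)\in T\times\ft^*$. Since $[G,G]$ is simply connected, Steinberg's theorem shows that the stabilizer $W'$ of this point is the Weyl group of the subsystem
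\[
\{\alpha:\ \alpha(t)=1,\ \alpha^\vee(\xi)=0\}.
\]
The exponential map identifies the completed local ring at $(t,\xi)$ with that of $V$ at $0$, equivariantly for $W'$. It carries $\bigcap_\alpha(\alpha-1,\alpha^\vee)^d$ to the ideal $I^{(d)}$ for $W'$. By the proof of Lemma \ref{lem:stab}, it carries $I_{\sign}(G)$ to the ideal $I_{\sign}$ for $W'$.

All three assertions can be checked on completed local rings, and $W'=W$ at the point $(1,0)$. The components of a subsystem of $A_n$, $B_2$, $G_2$ or $D_4$ are again of these types. Subsystems of type $E_7$ or $E_8$ occur only inside $E_7$ and $E_8$. So (i), (ii) and (iii) follow from Theorems \ref{thm:equal}, \ref{thm:alt} and \ref{thm:model}, respectively. \qed

\end{document}
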